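\documentclass{amsart}
\usepackage[margin=1.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Cor}[subsubsection]{Corollary}
\newtheorem{Conj}{Conjecture}
\newtheorem{mainThm}{Theorem}
\theoremstyle{remark}
\newtheorem{Eg}[subsubsection]{Example}
\newtheorem{Rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\OE}{\mathcal{O}_E}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Gr}{\operatorname{Gr}}

\title[Algebraic independence of $p$-adic exponentials]{Galois conjugation and algebraic independence of $p$-adic exponentials}
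\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $p$-adic analog of Gelfond's theorem on the algebraic independence of $\alpha^\beta$ and $\alpha^{\beta^2}$ for every non-Galois cubic irrational $\beta$ that remains cubic over $\qp(\alpha)$. We also prove that the $p$-adic Lindemann--Weierstrass and Schanuel conjectures hold for any $n$ elements of a $p$-adic field after multiplication by an explicit radical, or root of unity, depending only on $n$ and the field. Both proofs use Galois conjugation to produce many algebraic relations from a single one, and an argument of Ax to show that linear relations among the conjugates force the transcendence degree down further.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
If $x_1,\ldots,x_n$ are algebraic numbers that are linearly independent over $\Q$, then the complex numbers
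\[ e^{x_1},\ldots,e^{x_n} \]
are algebraically independent. This is the theorem of Lindemann and Weierstrass. A second classical result, due to Gelfond \cite{Gelfond}, says that $\alpha^\beta$ and $\alpha^{\beta^2}$ are algebraically independent when $\alpha\neq 0,1$ is algebraic and $\beta$ is a cubic irrational. Much of transcendence theory carries over to the $p$-adic exponential, but the proofs of these two theorems depend on the complex exponential being entire. Their $p$-adic analogs are recorded as conjectures in Waldschmidt's list of open problems \cite[\S 3]{WaldschmidtOpen}.

In this paper, we prove the $p$-adic analog of Gelfond's theorem for all non-Galois $\beta$ that remain cubic over $\qp(\alpha)$. We also prove the $p$-adic Lindemann--Weierstrass conjecture, and indeed Schanuel's conjecture, for arbitrarily many numbers lying in a suitable Galois eigenspace. Neither conjecture is proved in full; see Remarks \ref{Rem:Open} and \ref{Rem:OpenII}. Our substitute for a large radius of convergence is the large group of symmetries of the $p$-adic exponential: it commutes with $\Gal(\Qb/\qp)$, whereas the only non-trivial continuous automorphism of $\mathbb{C}$ is complex conjugation.

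\subsection{Gelfond's problem for cubic irrationals}
Let $\Qb$ be an algebraic closure of $\qp$, with $|p|=1/p$, and let
\[ \D=\{z\in\Qb : |z|<p^{-1/(p-1)}\} \]
be the disc of convergence of $\exp$. Unless another base field is named, algebraicity and transcendence are meant over $\Q$, and $\overline{\Q}\subset\Qb$ is the field of algebraic numbers. For $|\alpha-1|<1$ we write $\alpha^b=\exp(b\log\alpha)$ whenever $b\log\alpha\in\D$.

\begin{Conj}\label{Conj:Gelfond}
Let $\alpha\in\overline{\Q}$ satisfy $|\alpha-1|<1$ and $\log\alpha\neq0$, and let $\beta\in\overline{\Q}$ have degree three over $\Q$. If $\alpha^\beta$ and $\alpha^{\beta^2}$ are defined, then they are algebraically independent.
\end{Conj}

Replacing $\alpha$ by $\alpha^{p^j}$ does not affect algebraic independence, and for large $j$ it ensures convergence. We make this replacement without comment when it is needed.

Mahler \cite{Mahler} proved that each of the two numbers is transcendental. For $\beta$ of degree $d\geq4$, Adams \cite{Adams} proved that two of $\alpha^\beta,\ldots,\alpha^{\beta^{d-1}}$ are algebraically independent. Lower bounds of size about $d/2$ for the transcendence degree come from the work of Philippon \cite{PhilipponCriteria}; see also Nesterenko \cite{Nesterenko}. For $d=3$ these give nothing beyond Mahler's theorem, and we know of no pair $(\alpha,\beta)$ for which Conjecture \ref{Conj:Gelfond} had been proved. Our first main theorem is the following.

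\begin{mainThm}\label{Thm:Gelfond}
Let $\alpha$ and $\beta$ be as in Conjecture \ref{Conj:Gelfond}. If $\Q(\beta)$ is not Galois over $\Q$ and $\beta$ has degree three over $\qp(\alpha)$, then $\alpha^\beta$ and $\alpha^{\beta^2}$ are algebraically independent.
\end{mainThm}

\begin{Eg}
Since $2$ is not a cube modulo $7$, the $7$-adic numbers $8^{\sqrt[3]{2}}$ and $8^{\sqrt[3]{4}}$ are algebraically independent. For every prime $p$, the theorem applies to $\alpha=1+p^2$ and $\beta=\sqrt[3]{p}$. For a fixed non-Galois $\beta$, it applies to all algebraic $\alpha\in\qp$ as in the conjecture whenever $p$ is inert in $\Q(\beta)$, and thus for a set of primes of density $1/3$.
\end{Eg}

Without any local hypothesis, we obtain the conjecture for one pair out of three.

\begin{Prop}\label{Prop:OneOfThree}
Let $p$ be any prime and let $\beta\in\overline{\Q}$ have degree three over $\Q$.
\begin{enumerate}
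\item Suppose that $\Q(\beta)$ is not Galois over $\Q$. Then, for every $\alpha$, Conjecture \ref{Conj:Gelfond} holds for at least one of the three conjugates of $\beta$.
\item Let $\alpha_1,\alpha_2\in\overline{\Q}$ be multiplicatively independent, with $|\alpha_i-1|<1$. Then Conjecture \ref{Conj:Gelfond} holds for at least one of $(\alpha_1,\beta)$, $(\alpha_2,\beta)$, and $(\alpha_1\alpha_2,\beta)$.
\end{enumerate}
\end{Prop}

\begin{Rem}\label{Rem:Open}
Conjecture \ref{Conj:Gelfond} remains open in general when $\Q(\beta)$ is cyclic, and when the minimal polynomial of $\beta$ has a root in $\qp(\alpha)$.
\end{Rem}

\subsection{Schanuel's conjecture on Galois eigenspaces}
Let $x_1,\ldots,x_n\in\D$ be linearly independent over $\Q$. The $p$-adic Schanuel conjecture predicts that the $x_i$ and the $\exp(x_i)$ together generate a field of transcendence degree at least $n$. The $p$-adic Lindemann--Weierstrass conjecture is the case where the $x_i$ are algebraic. The results of \cite{PhilipponCriteria,Nesterenko} require the $x_i$ to have some multiplicative structure, for example to be a basis of a number field, and even then they give only about half of the predicted transcendence degree. Our second main theorem gives the full transcendence degree, using the exponentials alone. We write $\varphi$ for Euler's function, and recall that $m/\varphi(m)$ is unbounded, even on odd squarefree integers prime to $p$.

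\begin{mainThm}\label{Thm:Schanuel}
Let $n$ and $m$ be positive integers with $m\geq 8n^3\varphi(m)$. Let $\zeta$ be a primitive $m$-th root of unity and let $\sigma\in\Gal(\Qb/\qp(\zeta))$. If $x_1,\ldots,x_n\in\D$ are linearly independent over $\Q$ and satisfy $\sigma(x_i)=\zeta x_i$, then
\[ \exp(x_1),\ldots,\exp(x_n) \]
are algebraically independent.
\end{mainThm}

Any tuple can be moved into such an eigenspace by scaling.

\begin{Cor}\label{Cor:Radical}
Let $E/\qp$ be a finite extension, and let $m$ be an odd squarefree integer, prime to $p$, with $m\geq8n^3\varphi(m)$. Let $\gamma$ be either
\begin{itemize}
\item an $m$-th root of a uniformizer of $E$, or
\item a root of unity of order $m^k$, with $k$ sufficiently large in terms of $E$ and $m$.
\end{itemize}
Then $\exp(\gamma x_1),\ldots,\exp(\gamma x_n)$ are algebraically independent for all $x_1,\ldots,x_n\in E\cap\D$ that are linearly independent over $\Q$.
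\end{Cor}

\begin{Eg}
Take $E=\qp$ and $\gamma=p^{1/m}$. If $a_1,\ldots,a_n\in1+p^2\Z_p$ are multiplicatively independent, then $a_1^\gamma,\ldots,a_n^\gamma$ are algebraically independent. The $a_i$ need not be algebraic, and no Diophantine condition is imposed on them.
\end{Eg}

\begin{Rem}\label{Rem:OpenII}
The conclusion of Corollary \ref{Cor:Radical} is false for $\gamma=1$, as one sees by taking $x_1$ to be the logarithm of an algebraic number. Our method thus depends on the twist in an essential way. It says nothing about the Lindemann--Weierstrass conjecture for algebraic numbers lying in $\qp$.
\end{Rem}

\subsection{Sketch of proof}
For a finite dimensional $\Q$-subspace $V\subset\Qb$, let $t(V)$ be the transcendence degree of the field generated by $\exp(V\cap\D)$. This is unchanged when $V$ is replaced by a Galois conjugate. Suppose that $q$ conjugate embeddings of $V$ add up to zero. Then the sum of their images has transcendence degree at most $(q-1)t(V)$. Proposition \ref{Prop:Drop} improves this trivial bound by a definite amount, provided that $0<t(V)<\dim V$ and that $V$ satisfies a semistability condition.

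To prove Theorem \ref{Thm:Schanuel}, we apply this improvement successively to the relations $\sum_{\eta^q=1}\eta=0$, for the odd primes $q$ dividing $m$. The prime $q$ contributes a relative gain of size about $1/q$. Starting from one algebraic relation, these gains accumulate until they contradict Philippon's lower bound.

For Theorem \ref{Thm:Gelfond} we need a second ingredient. The transcendence method in $r$ variables applies to $\Q$-subspaces $X\subset\overline{\Q}^r$ and $Y\subset\Qb^r$, of dimensions $d$ and $l$, that are in sufficiently general position. It gives two algebraically independent numbers among the $\exp\langle x,y\rangle$ if
\begin{equation}\label{Eq:Numerology}
\frac{2r}{d}+\frac{r}{l}<1.
\end{equation}
Gelfond's problem has $(r,d,l)=(1,3,3)$, where equality holds. This is enough over $\mathbb{C}$, but not over $\Qb$. However, if Theorem \ref{Thm:Gelfond} failed, then Proposition \ref{Prop:Drop} would give $t(V\log\alpha)\leq1$, where $V$ is the sum of the three conjugates of $\Q(\beta)$. This is a hyperplane in the Galois closure. In one variable such a hyperplane supplies the configurations $(1,3,3)$ and $(1,4,2)$, both of which again give equality. In two variables it supplies the intermediate configuration $(2,7,5)$, for which the left-hand side of \eqref{Eq:Numerology} is $34/35$.

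\begin{Rem}
Complex conjugation has been used to sharpen transcendence results by Diaz \cite{Diaz}, among others. Lemma \ref{Lem:Ax} is a variant of Ax's theorem \cite{Ax}, and its proof is his argument. The method of \S\ref{Sec:Criterion} is standard: it combines Gelfond's criterion, Philippon's zero estimate \cite{PhilipponZeros}, and an auxiliary function of the kind introduced by Waldschmidt \cite{WaldschmidtVariables,WaldschmidtActa}. Passing to matrices of higher rank in order to exploit a given relation is an idea that appears in the work of Roy \cite{Roy} and Roy--Waldschmidt \cite{RoyWaldschmidt}. The points we believe to be new are Proposition \ref{Prop:Drop}, its iteration along a cyclotomic tower, and the use of the configuration $(2,7,5)$.
\end{Rem}

\subsection{Leitfaden}
In \S\ref{Sec:Differentials}, we express transcendence degrees in terms of K\"ahler differentials and prove Proposition \ref{Prop:Drop}. In \S\ref{Sec:Criterion}, we prove a precise form of the criterion \eqref{Eq:Numerology}. In \S\ref{Sec:Cubic}, we combine these results to prove Theorem \ref{Thm:Gelfond} and Proposition \ref{Prop:OneOfThree}. In \S\ref{Sec:Eigenspaces}, which depends only on \S\ref{Sec:Differentials}, we prove Theorem \ref{Thm:Schanuel} and Corollary \ref{Cor:Radical}.

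\section{Transcendence degrees and differentials}\label{Sec:Differentials}
In this section we study how the transcendence degree of a space of exponentials behaves under sums. In \S\ref{Sub:Prelim}, we fix notation and recall two known transcendence results. In \S\ref{Sub:Ax}, we bound from below the rank of a space of logarithmic forms with constant coefficients, and in \S\ref{Sub:Drop}, we deduce the key inequality (Proposition \ref{Prop:Drop}).

\subsection{Preliminaries}\label{Sub:Prelim}
For a subfield $k\subset\Qb$, write $\Omega_k$ for the module of K\"ahler differentials of the abstract field $\Qb$ over $k$. As we are in characteristic zero, elements of $\Qb$ are algebraically independent over $k$ if and only if their differentials in $\Omega_k$ are linearly independent. Moreover, for $k\subset k'\subset\Qb$ there is an exact sequence
\begin{equation}\label{Eq:Exact}
0\to\Omega_{k'/k}\otimes_{k'}\Qb\to\Omega_k\to\Omega_{k'}\to0.
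\end{equation}

\subsubsection{}
For $x\in\Qb$, choose $j\geq0$ with $p^jx\in\D$ and set
\[ \omega_k(x)=p^{-j}\,\frac{d\exp(p^jx)}{\exp(p^jx)}\in\Omega_k. \]
This does not depend on $j$, and it is $\Q$-linear in $x$. For a finite dimensional $\Q$-subspace $V\subset\Qb$, we extend $\omega_k$ to a $\Qb$-linear map $V\otimes_\Q\Qb\to\Omega_k$, and we write $t_k(V)$ for its rank. Thus $t_k(V)$ is the transcendence degree of $k(\exp(V\cap\D))$ over $k$. We omit the subscript when $k=\Q$. Note that $\omega(\log\alpha)=0$ if $\alpha$ is algebraic.

\begin{Lem}\label{Lem:Formal}
Let $U,V\subset\Qb$ be finite dimensional $\Q$-subspaces.
\begin{enumerate}
\item We have $t(U+V)+t(U\cap V)\leq t(U)+t(V)$.
\item For $\sigma\in\Gal(\Qb/\qp)$, we have $t(\sigma V)=t(V)$.
\end{enumerate}
\end{Lem}
\begin{proof}
The span of $\omega(U+V)$ is the sum of the spans of $\omega(U)$ and $\omega(V)$, and their intersection contains $\omega(U\cap V)$. This gives (1). Part (2) holds because $\sigma$ is an isometric field automorphism, so that it commutes with $\exp$ and preserves transcendence degrees.
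\end{proof}

\begin{Def}
The \emph{slope} of a non-zero finite dimensional $\Q$-subspace $V\subset\Qb$ is $\rho(V)=t(V)/\dim V\in[0,1]$. We call $V$ \emph{semistable} if $t(U)\geq\rho(V)\dim U$ for every $\Q$-subspace $U\subset V$.
\end{Def}

\subsubsection{}
We will use the $p$-adic Gelfond--Schneider theorem in the following form, see \cite{Mahler} or \cite{Brumer}.

\begin{Thm}[Mahler]\label{Thm:Mahler}
If $z\in\Qb^\times$ and $b\in\overline{\Q}\setminus\Q$, then $\omega(z)$ and $\omega(bz)$ are not both zero.
\end{Thm}

The next result is \cite[Th\'eor\`eme 2.12]{PhilipponCriteria}; see also \cite{Nesterenko}. It is needed only for Theorem \ref{Thm:Schanuel}.

\begin{Thm}[Philippon]\label{Thm:Philippon}
Let $x_1,\ldots,x_d$ and $y_1,\ldots,y_l$ be elements of $\Qb$ with all $x_iy_j\in\D$. Suppose that for every $\epsilon>0$ we have $|\sum_i h_ix_i|\geq\exp(-\|h\|^\epsilon)$ for all but finitely many $h\in\Z^d$, and that the $y_j$ satisfy the same condition. Then the $\exp(x_iy_j)$ generate a field of transcendence degree at least $\frac{dl}{d+l}-1$.
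\end{Thm}

\begin{Cor}\label{Cor:Philippon}
If $K\subset\overline{\Q}$ is a number field of degree $d$ and $z\in\Qb^\times$, then $t(Kz)\geq\frac d2-1$.
\end{Cor}
\begin{proof}
We may assume that $z\in\D$. Let $x_1,\ldots,x_d$ be an integral basis of $K$ and set $y_j=zx_j$. For $h\neq0$, the norm of $\sum h_ix_i$ is a non-zero integer of size $O(\|h\|^d)$. Hence $|\sum h_ix_i|\gg\|h\|^{-d}$, and Theorem \ref{Thm:Philippon} applies.
\end{proof}

\subsection{Logarithmic forms with constant coefficients}\label{Sub:Ax}
We recall two facts from \cite{Ax}; see also \cite{Rosenlicht}. Let $k\subset\Qb$ be a subfield.
\begin{itemize}
\item A $k$-linear derivation $D$ of $\Qb$ acts on $\Omega_k$ by the Lie derivative $L_D$. This is the additive map with $L_D(a\,db)=D(a)\,db+a\,d(Db)$. In particular, $L_D(du/u)=d(Du/u)$.
\item If $b_1,\ldots,b_s\in k$ are linearly independent over $\Q$ and $\sum_j b_j\,du_j/u_j=0$ in $\Omega_k$, then every $u_j$ is algebraic over $k$, see \cite[Proposition 4]{Rosenlicht}.
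\end{itemize}

\begin{Lem}\label{Lem:Ax}
Let $k\subset\Qb$ be a subfield, let $V\subset\Qb$ be a finite dimensional $\Q$-subspace, and let $M\subset V\otimes_\Q k$ be a $k$-subspace. Write $A\subset\Omega_k$ for the $\Qb$-span of $\omega_k(M)$. Then there is a $\Q$-subspace $U\subset V$ such that
\[ \dim A\geq t_k(U)+\dim_kM-\dim_k\bigl(M\cap(U\otimes k)\bigr). \]
\end{Lem}
\begin{proof}
Let $\Delta$ be the set of $k$-linear derivations of $\Qb$ which, as linear forms on $\Omega_k$, vanish on $A$. Let $k'$ be their common field of constants. By linear algebra,
\[ k'=\{c\in\Qb: dc\in A\}. \]
Set $U=\{x\in V:\omega_{k'}(x)=0\}$. By \eqref{Eq:Exact}, the kernel of $\Omega_k\to\Omega_{k'}$ is contained in $A$, and by definition it contains $\omega_k(U)$. So this kernel has dimension at least $t_k(U)$. Choose $\mu_1,\ldots,\mu_s\in M$ lifting a basis of $M/(M\cap(U\otimes k))$. It remains to show that the forms $\omega_{k'}(\mu_i)$ are linearly independent over $\Qb$.

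Suppose not, and choose a relation $\sum_i c_i\,\omega_{k'}(\mu_i)=0$ with as few non-zero coefficients as possible, one of them equal to $1$. Each $D\in\Delta$ is $k'$-linear. As $\mu_i$ has coefficients in $k$, we have
\[ L_D\,\omega_{k'}(\mu_i)=d\,\langle D,\omega_k(\mu_i)\rangle=0 \quad\text{in }\Omega_{k'}. \]
Applying $L_D$ therefore gives the shorter relation $\sum_iD(c_i)\,\omega_{k'}(\mu_i)=0$, so that $D(c_i)=0$ for all $i$. It follows that every $c_i$ lies in $k'$.

Thus $\mu=\sum_ic_i\mu_i$ lies in $V\otimes k'$ and satisfies $\omega_{k'}(\mu)=0$. Write $\mu=\sum_jx_j\otimes b_j$ with $x_j\in V\cap\D$ and with the $b_j\in k'$ linearly independent over $\Q$. By the second fact above, each $\exp(x_j)$ is algebraic over $k'$, which means that $x_j\in U$. So $\mu$ maps to zero in $(V/U)\otimes k'$. This is a contradiction, because the $\mu_i$ are linearly independent in $(V/U)\otimes k$ and remain so after extending scalars to $k'$.
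\end{proof}

\subsection{Linear relations between semistable spaces}\label{Sub:Drop}
The following proposition is used in the proofs of both main theorems.

\begin{Prop}\label{Prop:Drop}
Let $B$ be a $\Q$-vector space of finite dimension $v\geq1$, let $q\geq3$, and let $\iota_1,\ldots,\iota_q:B\to\Qb$ be injective $\Q$-linear maps with $\iota_1+\cdots+\iota_q=0$. If the spaces $\iota_iB$ are all semistable of the same slope $\rho$, then
\[ t(\iota_1B+\cdots+\iota_qB)\leq(q-1)\rho v-\frac{q-2}{q-1}\,\rho(1-\rho)v. \]
\end{Prop}
\begin{proof}
Let $\omega_i:B\otimes\Qb\to\Omega$ be the $\Qb$-linear extension of $\omega\circ\iota_i$. Its image $W_i$ has dimension $\rho v$, its kernel $N_i$ has dimension $(1-\rho)v$, and $\sum_i\omega_i=0$. Set
\[ g=(q-1)\rho v-\dim(W_1+\cdots+W_q),\qquad e=\min_{i\neq j}\dim(W_i\cap W_j). \]
After renumbering, we may assume that $e=\dim(W_1\cap W_2)$. We will show that
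\begin{equation}\label{Eq:TwoBounds}
g\geq(q-2)e\qquad\text{and}\qquad g\geq\rho(1-\rho)v-e.
\end{equation}
The proposition follows by adding $q-2$ times the second inequality to the first.

For the first inequality, note that $W_q\subset W_1+\cdots+W_{q-1}$, and that each of $W_2,\ldots,W_{q-1}$ increases the dimension of the sum of its predecessors by at most $\rho v-e$.

For the second inequality, consider the complex
\[ B\otimes\Qb\xrightarrow{(\omega_i)_i}W_1\oplus\cdots\oplus W_q\to W_1+\cdots+W_q. \]
The second map is surjective, and the kernel of the first is contained in $N_1\cap N_2$. Hence $\dim\sum_iW_i\leq q\rho v-v+\dim(N_1\cap N_2)$, or equivalently
\begin{equation}\label{Eq:GainKernel}
g\geq\dim N_1-\dim(N_1\cap N_2)=\dim\omega_2(N_1).
\end{equation}

Let $k=\Q(\exp(\iota_1B\cap\D))$. By \eqref{Eq:Exact}, we have $W_1=\Omega_{k/\Q}\otimes_k\Qb$ and $\Omega_k=\Omega/W_1$. The map $\omega_1$ is the base change of a $k$-linear map $B\otimes k\to\Omega_{k/\Q}$, so $N_1$ is the base change of a $k$-subspace of $B\otimes k$. Let $M\subset\iota_2B\otimes k$ be the image of this subspace under $\iota_2\otimes1$. Then $\dim_kM=(1-\rho)v$, and the span of $\omega_k(M)$ is the image of $\omega_2(N_1)$ in $\Omega/W_1$. By Lemma \ref{Lem:Ax}, there is a subspace $U\subset\iota_2B$ with
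\[ \dim\omega_2(N_1)\geq t_k(U)+(1-\rho)v-h,\qquad h=\dim_k\bigl(M\cap(U\otimes k)\bigr). \]
The span of $\omega(U)$ lies in $W_2$, so it meets $W_1$ in dimension at most $e$. Since $\iota_2B$ is semistable, we get
\[ t_k(U)\geq t(U)-e\geq\rho\dim U-e\geq\rho h-e. \]
Finally $h\leq(1-\rho)v$, and so
\[ \dim\omega_2(N_1)\geq(1-\rho)v-(1-\rho)h-e\geq\rho(1-\rho)v-e. \]
Together with \eqref{Eq:GainKernel}, this proves the second inequality in \eqref{Eq:TwoBounds}.
\end{proof}

\begin{Cor}\label{Cor:ThreePlanes}
Let $B$ be a $\Q$-vector space of dimension two, and let $\iota_1,\iota_2,\iota_3:B\to\Qb$ be $\Q$-linear maps with sum zero. Suppose that, for each $i$, the map $\omega\circ\iota_i$ is injective on $B$ and $t(\iota_iB)\leq1$. Then $t(\iota_1B+\iota_2B+\iota_3B)\leq1$.
\end{Cor}
\begin{proof}
Every non-zero subspace $U\subset\iota_iB$ has $t(U)=1$, so $\iota_iB$ is semistable of slope $\frac12$. Proposition \ref{Prop:Drop} bounds the integer in question by $\frac74$.
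\end{proof}

\section{A criterion in several variables}\label{Sec:Criterion}
In this section we give a sufficient condition for a space of exponentials to have transcendence degree at least two. We state it in \S\ref{Sub:Statement}, collect the tools for its proof in \S\ref{Sub:Tools}, and prove it in \S\ref{Sub:CriterionProof}.

\subsection{Statement}\label{Sub:Statement}
Let $r\geq1$ and let $\langle-,-\rangle$ be the standard bilinear form on $\Qb^r$. Let $X\subset\overline{\Q}^r$ and $Y\subset\Qb^r$ be finite dimensional $\Q$-subspaces, and write $\langle X,Y\rangle\subset\Qb$ for the $\Q$-span of the $\langle x,y\rangle$. For a $\Q$-subspace $X'\subset X$, let $r(X')$ be the dimension of its $\Qb$-span, and let $l(X')$ be the codimension in $Y$ of $\{y\in Y:\langle X',y\rangle=0\}$.

\begin{Prop}\label{Prop:Criterion}
Suppose that there is a real number $0<\delta<1$ such that:
\begin{enumerate}
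\item We have $\delta\dim X>2r$.
\item For every non-zero $\Q$-subspace $X'\subset X$, we have
\[ r(X')+(1-\delta)\,l(X')>\delta\dim X'. \]
\end{enumerate}
Then $t(\langle X,Y\rangle)\geq2$.
\end{Prop}

\subsection{Gelfond's criterion and the zero estimate}\label{Sub:Tools}
The \emph{length} of a polynomial over $\Z$ is the sum of the archimedean absolute values of its coefficients. We need the following form of Gelfond's criterion, whose $p$-adic version goes back to \cite{Adams}. We include the short proof.

\begin{Lem}\label{Lem:GelfondCriterion}
Let $\mathbf{g}\in\Qb^s$ and let $a>2$. Suppose that for every large integer $N$ there is a polynomial $R_N\in\Z[Z_1,\ldots,Z_s]$, whose degree and logarithmic length are $O(N\log N)$, such that
\[ 0<|R_N(\mathbf{g})|\leq e^{-N^a}. \]
Then $\Q(\mathbf{g})$ has transcendence degree at least two.
\end{Lem}
\begin{proof}
Suppose not. Then there is a transcendental $\theta\in\Qb$ with $|\theta|\leq1$ such that $K=\Q(\theta,\mathbf{g})$ has finite degree $\nu$ over $\Q(\theta)$. In a basis of $K$ over $\Q(\theta)$, multiplication by the $i$-th coordinate of $\mathbf{g}$ has matrix $A_i(\theta)/f(\theta)$, where $f$ and the entries of $A_i$ lie in $\Z[T]$. Set
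\[ P_N=\det\bigl(f^{\deg R_N}R_N(A_1/f,\ldots,A_s/f)\bigr)\in\Z[T]. \]
Its degree and logarithmic length are $O(N\log N)$. Its value at $\theta$ is $f(\theta)^{\nu\deg R_N}$ times the norm of $R_N(\mathbf{g})$, and so it is non-zero. Each conjugate of $R_N(\mathbf{g})$ over $\Q(\theta)$ has absolute value at most $e^{O(N\log N)}$. Hence $-\log|P_N(\theta)|\geq N^a/2$ for large $N$.

For non-zero $P\in\Z[T]$, let $\mathrm{s}(P)$ be the sum of its degree and its logarithmic Mahler measure. This is additive on products and positive on irreducible elements. Since the Mahler measure is at most the length, there is a constant $c$ with $\mathrm{s}(P_N)\leq cN\log N$. Thus $P_N$ has an irreducible factor $Q_N$ in $\Z[T]$ with
\[ -\log|Q_N(\theta)|\geq\frac{N^{a-1}}{2c\log N}\,\mathrm{s}(Q_N),\qquad \mathrm{s}(Q_N)\leq cN\log N. \]
A constant $Q$ satisfies $-\log|Q|\leq\mathrm{s}(Q)$, so $Q_N$ is non-constant for large $N$. As $a>2$, for large $N$ both $|Q_N(\theta)|$ and $|Q_{N+1}(\theta)|$ are smaller than $e^{-\mathrm{s}(Q_N)\mathrm{s}(Q_{N+1})}$.

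The resultant of $Q_N$ and $Q_{N+1}$ lies in the ideal they generate in $\Z[T]$, so its $p$-adic absolute value obeys the same bound. On the other hand, its expression in terms of the complex roots shows that its archimedean absolute value is at most $e^{\mathrm{s}(Q_N)\mathrm{s}(Q_{N+1})}$. It is therefore zero, and $Q_{N+1}=\pm Q_N$ for all large $N$. Letting $N\to\infty$, we find that $\theta$ is a root of this polynomial, a contradiction.
\end{proof}

\subsubsection{}
We also need the zero estimate of \cite[Th\'eor\`eme 2.1]{PhilipponZeros} for the torus $G=\gm^d$ over $\Qb$. For $\Sigma\subset G(\Qb)$, write $\Sigma[d]$ for the set of products of $d$ elements of $\Sigma$. We view elements of $\Lie G$ as invariant derivations.

\begin{Thm}[Philippon]\label{Thm:Zeros}
There is a constant $c(d)$ with the following property. Let $W\subset\Lie G$ be a subspace, let $\Sigma\subset G(\Qb)$ be a finite set containing $1$, and let $D,T\geq1$ be integers. Suppose that a non-zero polynomial of total degree at most $D$ vanishes on $\Sigma[d]$, together with all of its derivatives along $W$ of order at most $dT$. Then there is a subtorus $H\neq G$ such that
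\[ \binom{T+r'}{r'}\cdot\#(\Sigma H/H)\leq c(d)\,D^{d-\dim H},\qquad r'=\dim W/(W\cap\Lie H). \]
\end{Thm}

\subsection{Proof of the criterion}\label{Sub:CriterionProof}
We construct an exponential sum that is uniformly small on a polydisc, and then use the zero estimate to find a non-zero value of one of its derivatives.

\begin{proof}[Proof of Proposition \ref{Prop:Criterion}]
Suppose that $t(\langle X,Y\rangle)\leq1$. Choose a finite extension $E/\qp$, a basis $x_1,\ldots,x_d$ of $X$ lying in $p^2\mathcal{O}_E^r$, and a basis $y_1,\ldots,y_l$ of $Y$ lying in $\mathcal{O}_E^r$. We can then choose a transcendental $\theta\in\mathcal{O}_E$ such that all of the $\exp\langle x_i,y_j\rangle$ are algebraic over $\Q(\theta)$. Let $\mathbf{g}$ be the tuple consisting of $\theta$, the coordinates of the $x_i$, and the $\exp\langle x_i,y_j\rangle$. The field $\Q(\mathbf{g})$ has transcendence degree one. Using (1), fix $u$ with
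\[ 2<u<\frac{2+d\delta}{r+1}. \]
Let $N$ be a large integer and set $U=\lceil N^u\rceil$.

For $h\in\Z^d$ write $x_h=\sum_ih_ix_i$. Consider the functions
\[ F(w)=\sum_{0\leq h_1,\ldots,h_d\leq N^\delta}a_h(\theta)\exp\langle x_h,w\rangle=\sum_{\tau\in\Z_{\geq0}^r}f_\tau w^\tau, \]
where each $a_h\in\Z[T]$ has degree less than $N$. We have $f_\tau=\sum_ha_h(\theta)x_h^\tau/\tau!$, which lies in $p^{|\tau|}\mathcal{O}_E$; here $|\tau|=\tau_1+\cdots+\tau_r$. There are at least $2^{N^{2+d\delta}}$ families $(a_h)$ with all coefficients in $[0,2^N)$. There are at most $p^{[E:\qp]U^{r+1}}$ possibilities for the classes modulo $p^U$ of the $f_\tau$ with $|\tau|<U$. By the choice of $u$, two distinct families give the same classes once $N$ is large. Their difference is a non-zero family $(a_h)$, with coefficients of size at most $2^N$, for which every $f_\tau$ lies in $p^U\mathcal{O}_E$. For the corresponding function $F$ we thus have
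\begin{equation}\label{Eq:Small}
|\partial^\tau F(y)|\leq p^{-U}\quad\text{for all }\tau\in\Z_{\geq0}^r\text{ and all }y\in\mathcal{O}_E^r.
\end{equation}

Let $\Phi(w)=(\exp\langle x_i,w\rangle)_i\in\gm^d$, and let $W\subset\Lie\gm^d$ be the image of $w\mapsto(\langle x_i,w\rangle)_i$. Then $F=P\circ\Phi$, where $P=\sum_ha_h(\theta)Z^h$ has degree at most $dN^\delta$. The polynomial $P$ is non-zero because $\theta$ is transcendental. We claim that $\partial^\tau F(y)\neq0$ for some $\tau$ and $y$ satisfying
\begin{equation}\label{Eq:Range}
|\tau|\leq dN,\qquad y=\sum_js_jy_j\quad\text{with }s_j\in\Z,\ 0\leq s_j\leq dN^{1-\delta}.
\end{equation}
Otherwise Theorem \ref{Thm:Zeros} applies with $T=N$ and
\[ \Sigma=\Bigl\{\Phi\bigl(\textstyle\sum_js_jy_j\bigr):s_j\in\Z,\ 0\leq s_j\leq N^{1-\delta}\Bigr\}, \]
and produces a subtorus $H$. Let $X'\subset X$ be the span of the $x_h$, as $h$ runs over the characters of $\gm^d$ that are trivial on $H$. Then $\dim X'=d-\dim H>0$ and $r'=r(X')$. Since $\exp$ is injective on $\D$, a point $\Phi(y)$ with $y\in\mathcal{O}_E^r$ lies in $H$ if and only if $\langle X',y\rangle=0$. Hence $\#(\Sigma H/H)\geq N^{(1-\delta)l(X')}$, and we obtain
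\[ N^{r(X')+(1-\delta)l(X')}\leq c\,N^{\delta\dim X'} \]
with $c$ depending only on $d$ and $r$. There are finitely many possibilities for the triple $(r(X'),l(X'),\dim X')$, so this contradicts (2) when $N$ is large. The claim follows.

For $\tau$ and $y$ as in the claim, we have
\[ \partial^\tau F(y)=\sum_ha_h(\theta)\,x_h^\tau\prod_{i,j}\bigl(\exp\langle x_i,y_j\rangle\bigr)^{h_is_j}. \]
By \eqref{Eq:Range}, the right-hand side is the value at $\mathbf{g}$ of a polynomial over $\Z$ of degree $O(N)$ and logarithmic length $O(N\log N)$. In view of \eqref{Eq:Small}, Lemma \ref{Lem:GelfondCriterion} applies with any $a\in(2,u)$. This contradicts the fact that $\Q(\mathbf{g})$ has transcendence degree one.
\end{proof}

\section{Cubic irrationals}\label{Sec:Cubic}
In this section we prove Theorem \ref{Thm:Gelfond} and Proposition \ref{Prop:OneOfThree}. In \S\ref{Sub:Sextic}, we apply Proposition \ref{Prop:Criterion} to hyperplanes in sextic fields. In \S\ref{Sub:CubicProof}, we show that three conjugate counterexamples to Conjecture \ref{Conj:Gelfond} would give such a hyperplane with transcendence degree at most one.

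\subsection{Hyperplanes in sextic fields}\label{Sub:Sextic}
Let $L\subset\overline{\Q}$ be a number field of degree six.

\begin{Prop}\label{Prop:Hyperplane}
If $V\subset L$ is a $\Q$-subspace of dimension five and $z\in\Qb^\times$, then $t(zV)\geq2$.
\end{Prop}

The proof requires a subspace of $L^2$ in general position.

\begin{Lem}\label{Lem:Generic}
There is a $\Q$-subspace $X\subset L^2$ of dimension seven such that $\dim_\Q(X\cap\Lambda)\leq3$ for every $L$-line $\Lambda\subset L^2$.
\end{Lem}
\begin{proof}
We have $L^2\otimes_\Q\overline{\Q}=(\overline{\Q}^2)^{\oplus6}$. For an $L$-line $\Lambda$, the subspace $\Lambda\otimes_\Q\overline{\Q}$ is a direct sum of six lines, one in each summand. Subspaces of this shape are parametrized by $(\mathbb{P}^1)^6$. Consider the variety of triples consisting of such a six dimensional subspace, a four dimensional subspace of it, and a seven dimensional subspace of $L^2\otimes\overline{\Q}$ containing the latter. Its dimension is
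\[ 6+\dim\Gr(4,6)+\dim\Gr(3,8)=6+8+15=29. \]
Its image in $\Gr(7,12)$, which has dimension $35$, is therefore not Zariski dense. Since the $\Q$-points of the Grassmannian are Zariski dense, we may take $X$ to be a $\Q$-point outside this image.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Hyperplane}]
Write $V=\ker\psi$ for a non-zero linear form $\psi:L\to\Q$. The $\Q$-bilinear form $\psi(\langle x,y\rangle)$ on $L^2$ is non-degenerate, and we write $\perp$ for orthogonal complements with respect to it. Let $X$ be as in Lemma \ref{Lem:Generic} and set $Y=zX^\perp\subset\Qb^2$. Then $\dim Y=5$ and $\langle X,Y\rangle\subset zV$. It thus suffices to check the hypotheses of Proposition \ref{Prop:Criterion} with $r=2$ and a number $\delta$ satisfying
\[ \tfrac47<\delta<\tfrac7{12}. \]
Hypothesis (1) is the inequality $7\delta>4$. For (2), let $X'\subset X$ be non-zero, and note that $r(X')$ is the dimension of the $L$-span of $X'$.

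If $r(X')=2$, then $l(X')=5$ and $\dim X'\leq7$. We have $2+5(1-\delta)>7\delta$ because $\delta<\frac7{12}$.

If $r(X')=1$, then $X'$ spans an $L$-line $\Lambda$, and so $\dim X'\leq3$. Any $y\in X^\perp$ with $\langle X',y\rangle=0$ satisfies $\langle\Lambda,y\rangle=0$, and thus lies in $(X+\Lambda)^\perp$. Now $\dim(X+\Lambda)\geq7+6-3=10$, so this complement has dimension at most two. Hence $l(X')\geq3$, and we have $1+3(1-\delta)>3\delta$ because $\delta<\frac23$.
\end{proof}

\subsection{Conjugate cubic fields}\label{Sub:CubicProof}
We prove a slightly more general form of Theorem \ref{Thm:Gelfond}, in which $\exp(z)$ is allowed to be transcendental.

\begin{Thm}\label{Thm:Cubic}
Let $F$ be a cubic field that is not Galois over $\Q$, let $\tau_1,\tau_2,\tau_3:F\to\Qb$ be its embeddings, and let $z\in\Qb^\times$. Then
\[ t(z\,\tau_iF)\geq2 \]
for at least one $i$. If $F\otimes_\Q\qp(z)$ is a field, then this holds for every $i$.
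\end{Thm}
\begin{proof}
Let $L$ be the compositum of the $\tau_iF$ and set $V=\tau_1F+\tau_2F+\tau_3F$. By the normal basis theorem, $L$ is the regular representation $\Q\oplus\mathrm{sgn}\oplus S\oplus S$ of $\Gal(L/\Q)\simeq S_3$, where $S$ is the standard representation. The $\tau_iF$ are the fixed spaces of the three transpositions. A transposition fixes no non-zero vector of $\mathrm{sgn}$, and the three fixed lines in $S$ span $S$. So $V=\Q\oplus S\oplus S$ has dimension five, and $t(zV)\geq2$ by Proposition \ref{Prop:Hyperplane}.

Suppose that $t(z\,\tau_iF)\leq1$ for all $i$. We will show that $t(zV)\leq1$, which is a contradiction. If $\omega(z)\neq0$, then each $\omega(z\,\tau_iF)$ lies in the line spanned by $\omega(z)$, and hence so does $\omega(zV)$.

If $\omega(z)=0$, let $B\subset F$ be the plane of elements of trace zero, and define $\iota_i:B\to\Qb$ by $\iota_i(b)=z\,\tau_i(b)$. These maps add up to zero. Every non-zero element of $B$ is irrational, so $\omega\circ\iota_i$ is injective by Theorem \ref{Thm:Mahler}. Corollary \ref{Cor:ThreePlanes} now gives $t(\sum_i\iota_iB)\leq1$. Since $zV=\Q z+\sum_i\iota_iB$ and $\omega(z)=0$, we again find that $t(zV)\leq1$. This proves the first assertion.

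If $F\otimes_\Q\qp(z)$ is a field, then $\Gal(\Qb/\qp(z))$ permutes the spaces $z\,\tau_iF$ transitively. The second assertion therefore follows from Lemma \ref{Lem:Formal}-(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Gelfond} and Proposition \ref{Prop:OneOfThree}]
Let $F=\Q(\beta)$ and $z=\log\alpha$. As $\omega(z)=0$, Conjecture \ref{Conj:Gelfond} for $(\alpha,\beta)$ is equivalent to the inequality $t(zF)\geq2$. Since $z\in\qp(\alpha)$, Theorem \ref{Thm:Gelfond} and Proposition \ref{Prop:OneOfThree}-(1) follow from Theorem \ref{Thm:Cubic}.

For Proposition \ref{Prop:OneOfThree}-(2), set $z_1=\log\alpha_1$, $z_2=\log\alpha_2$, and $z_3=-z_1-z_2$. The kernel of $\log$ consists of roots of unity, so $z_1$ and $z_2$ are linearly independent over $\Q$. By Theorem \ref{Thm:Mahler} they are then linearly independent over $F$, and $Y=z_1F+z_2F$ has dimension six. Proposition \ref{Prop:Criterion} applies with $r=1$, $X=F$, and $\delta=\frac7{10}$, since $2<3\delta<1+6(1-\delta)$. It gives $t(Y)\geq2$.

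On the other hand, suppose that $t(z_iF)\leq1$ for all $i$. Let $B\subset F$ be the plane of elements of trace zero. By Theorem \ref{Thm:Mahler}, Corollary \ref{Cor:ThreePlanes} applies to the maps $\iota_i(b)=z_ib$. As $\omega(z_1)=\omega(z_2)=0$, it gives $t(Y)\leq1$, a contradiction.
\end{proof}

\section{Galois eigenspaces}\label{Sec:Eigenspaces}
In this section we prove Theorem \ref{Thm:Schanuel} and Corollary \ref{Cor:Radical}. In \S\ref{Sub:Tower}, we follow the minimal slope up a cyclotomic tower, and show that it decreases at a definite rate while staying bounded below. In \S\ref{Sub:SchanuelProof}, we compare these two estimates.

\subsection{Slopes in a cyclotomic tower}\label{Sub:Tower}
We use the notation of Theorem \ref{Thm:Schanuel}. The eigenspace
\[ \mathcal{E}=\{x\in\Qb:\sigma(x)=\zeta x\} \]
is a vector space over $\Q(\zeta)$, on which $\sigma^a$ acts as multiplication by $\zeta^a$. By Lemma \ref{Lem:Formal}-(2), for every finite dimensional $\Q$-subspace $U\subset\mathcal{E}$ we have
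\begin{equation}\label{Eq:Symmetry}
t(\xi U)=t(U)\quad\text{for all }\xi\in\mu_m.
\end{equation}

\subsubsection{}
Let $q_1,\ldots,q_s$ be the odd primes dividing $m$. For $0\leq j\leq s$, set
\[ K_j=\Q(\mu_{q_1\cdots q_j}),\qquad X_j=K_jx_1+\cdots+K_jx_n\subset\mathcal{E}. \]
Let $\rho_j$ be the minimum of $\rho(U)$ over all non-zero $\Q$-subspaces $U\subset X_j$. It exists because only finitely many slopes occur, and we have $\rho_0\geq\rho_1\geq\cdots\geq\rho_s$.

We call an index $j\geq1$ \emph{free} if $\dim_{K_j}X_j=\dim_{K_{j-1}}X_{j-1}$. These dimensions form a non-increasing sequence of positive integers starting at $n$, so at most $n-1$ indices are not free.

\begin{Lem}\label{Lem:Lower}
We have $\rho_s\geq\frac1{4n}$.
\end{Lem}
\begin{proof}
The function $U\mapsto t(U)-\rho_s\dim U$ is non-negative on subspaces of $X_s$. By Lemma \ref{Lem:Formal}-(1), the subspaces on which it vanishes are closed under sums, so there is a largest one $U\neq0$. By \eqref{Eq:Symmetry}, this subspace is stable under $\mu_{q_1\cdots q_s}$, and it is therefore a $K_s$-vector space.

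Let $d=[K_s:\Q]$. As $m\geq8\varphi(m)$, some $q_j$ is at least $5$, and so $d\geq4$. Corollary \ref{Cor:Philippon} gives $t(U)\geq\frac d2-1\geq\frac d4$, whereas $\dim U\leq nd$.
\end{proof}

\begin{Lem}\label{Lem:Step}
If $j$ is free, then
\[ \frac1{\rho_j}-1\geq\frac{q_j+2}{q_j+1}\left(\frac1{\rho_{j-1}}-1\right). \]
\end{Lem}
\begin{proof}
Write $q=q_j$ and $\rho=\rho_{j-1}$, and let $\eta$ be a primitive $q$-th root of unity. We have $X_j=\sum_{i=1}^{q-1}\eta^iX_{j-1}$. Since $j$ is free and $[K_j:K_{j-1}]=q-1$, comparing dimensions over $\Q$ shows that this sum is direct.

Choose $B\subset X_{j-1}$ of slope $\rho$. It is semistable by the minimality of $\rho$, and by \eqref{Eq:Symmetry} each $\eta^iB$ is semistable of the same slope. The subspace $\sum_{i=1}^q\eta^iB\subset X_j$ has dimension $(q-1)\dim B$. Applying Proposition \ref{Prop:Drop} to the maps $\iota_i(b)=\eta^ib$, we obtain
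\[ \rho_j\leq\rho\bigl(1-\kappa(1-\rho)\bigr),\qquad\kappa=\frac{q-2}{(q-1)^2}\geq\frac1{q+1}. \]
All of the slopes involved are positive by Lemma \ref{Lem:Lower}, and so
\[ \frac1{\rho_j}-1\geq\frac{1+\kappa(1-\rho)}{\rho}-1=(1+\kappa)\left(\frac1\rho-1\right).\qedhere \]
\end{proof}

\subsection{Proofs of the independence statements}\label{Sub:SchanuelProof}
It remains to multiply the inequalities of Lemma \ref{Lem:Step} together, and to exhibit the eigenspaces needed for the corollary.

\begin{proof}[Proof of Theorem \ref{Thm:Schanuel}]
Suppose that the $\exp(x_i)$ are algebraically dependent. Then $\rho_0\leq\rho(X_0)\leq1-\frac1n$. For $n=1$ this already contradicts Lemma \ref{Lem:Lower}, so assume that $n\geq2$. Lemmas \ref{Lem:Lower} and \ref{Lem:Step}, together with the monotonicity of the $\rho_j$, give
\begin{equation}\label{Eq:Final}
4n-1\geq\frac1{\rho_s}-1\geq\frac1{n-1}\prod_{j\text{ free}}\frac{q_j+2}{q_j+1}.
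\end{equation}
To estimate the product, we use the identities
\[ \frac{q+2}{q+1}=\frac q{q-1}\cdot\frac{(q-1)(q+2)}{q(q+1)},\qquad\prod_{k\geq3}\frac{(k-1)(k+2)}{k(k+1)}=\frac12. \]
Counting the prime $2$, at most $n$ prime divisors of $m$ are not of the form $q_j$ with $j$ free. Their contribution to $m/\varphi(m)=\prod_{q\mid m}\frac q{q-1}$ is at most $\prod_{k=2}^{n+1}\frac k{k-1}=n+1$. The right-hand side of \eqref{Eq:Final} is therefore at least
\[ \frac1{2(n-1)(n+1)}\cdot\frac m{\varphi(m)}\geq\frac{4n^3}{n^2-1}>4n, \]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Radical}]
Let $\zeta$ be a primitive $m$-th root of unity and set $E'=E(\zeta)$, an unramified extension of $E$. It suffices to show that $\gamma$ has degree $m$ over $E'(\gamma^m)$. Indeed, there is then a $\sigma\in\Gal(\Qb/E')$ with $\sigma(\gamma)=\zeta\gamma$, and Theorem \ref{Thm:Schanuel} applies to the numbers $\gamma x_i\in\D$.

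In the first case, $T^m-\gamma^m$ is an Eisenstein polynomial over $E'$. In the second case, let $Q$ be the cardinality of the residue field of $E'$, and for each prime $q\mid m$ let $a_q\geq1$ be the $q$-adic valuation of $Q-1$. The degree of $E'(\mu_{m^k})$ over $E'$ is the order of $Q$ modulo $m^k$. Since $m$ is odd and squarefree, this order equals $\prod_{q\mid m}q^{k-a_q}$ for $k\geq\max_qa_q$. Hence $[E'(\gamma):E'(\gamma^m)]=m$ as soon as $k>\max_qa_q$.
\end{proof}

\end{document}
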